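# A homotopical Graber–Harris–Starr theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the function field of a complex curve. Graber, Harris and Starr proved that a smooth projective rationally connected $K$-variety has a rational point. We prove that its space of rational points is contractible. The same holds for its dense open subsets, and for degenerations with smooth total space. For a constant smooth projective target, contractibility is equivalent to rational connectedness. As a special case we obtain Gaitsgory's conjecture on spaces of rational maps.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$, let $X$ be a smooth connected projective curve over $k$, and put $K=k(X)$. Varieties over $K$ are geometrically integral and quasi-projective. A smooth variety is called *rationally connected* if it has a smooth projective compactification that is geometrically rationally connected.

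Let $Y$ be a quasi-projective $K$-scheme, spread out over an open subset of $X$. Following Drinfeld and Barlev [Ba], the set $Y(K)$ is the set of $k$-points of a functor $\operatorname{Sect}(Y)$. An $S$-point is an $X$-morphism $U\to Y$, where $U\subset S\times X$ is open and meets every fibre over $S$. Two such morphisms are identified if they agree on a smaller $U$ of this kind. For a constant target this is Barlev's space of rational maps $\operatorname{GMap}(X,Y)$.

A functor $F$ has de Rham homology $H_\bullet(F)=\operatorname{colim}_{S\to F}H_\bullet(S)$. For $k=\mathbb C$ it also has a homotopy type $|F|=\operatorname{hocolim}_{S\to F}S(\mathbb C)$. It is *homologically contractible* if $H_\bullet(F)=k$, or equivalently if the pullback $\mathrm{Vect}\to\mathrm{Dmod}(F)$ is fully faithful [Ba, §6.1]. This property is a basic input to the geometric Langlands program, and the question is which targets have it.

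### Previous results

Homological contractibility was known for the following targets.

- Constant connected affine $Y$ covered by open subsets of $\mathbb A^n$ (Gaitsgory [Ga, Theorem 1.8.2]). Barlev [Ba, §6.2] replaced "affine" by "separated".
- Simply connected semisimple groups over $K$, with $\ell$-adic coefficients in any characteristic (Gaitsgory–Lurie [GL]).
- Intersections of hypersurfaces in the range of Tsen's theorem (Beraldo–Kazhdan–Schlank [BKS, Theorem 5.7]).

Gaitsgory conjectured it for every smooth connected $Y$ birational to $\mathbb A^n$ [Ga, Conjecture 1.8.6].

For general smooth projective rationally connected $Y$, the theorem of [GHS] says that $\operatorname{Sect}(Y)$ is nonempty. Recent work on rationally connected varieties proves Oka and approximation properties [DGX, ADGWX]. It also proves the integral Hodge conjecture and the vanishing of the Griffiths group for one-cycles [HW, TX]. We do not use these recent results. To my knowledge, the homotopy type of $\operatorname{Sect}(Y)$ had not been determined.

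### New results

**Theorem A.** *Let $Y$ be a smooth rationally connected $K$-variety, not necessarily proper. Then $\operatorname{Sect}(Y)$ is homologically contractible. If $k=\mathbb C$, then $|\operatorname{Sect}(Y)|$ is contractible.*

There is no hypothesis at the places of bad reduction. For $Y\subset\mathbb P^N_{\mathbb C(t)}$, the theorem says that the nonzero polynomial vectors $v(t)$ with $[v]\in Y(\mathbb C(t))$ form a weakly contractible space.

**Theorem B.** *Let $\pi:Y\to Z$ be a projective surjective morphism of smooth $K$-varieties with rationally connected generic fibre.*

1. *For every $z\in Z(K)$, however singular the fibre $Y_z$ is, $\operatorname{Sect}(Y_z)$ is homologically contractible. If $k=\mathbb C$, its homotopy type is contractible.*
2. *The map $\operatorname{Sect}(Y)\to\operatorname{Sect}(Z)$ is an isomorphism on homology. If $k=\mathbb C$, it is an equivalence of homotopy types.*

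Applied to the universal family of intersections of hypersurfaces, part 1 recovers the theorem of [BKS] in characteristic $0$.

**Theorem C.** *Let $Y$ be a smooth connected projective $k$-variety. Then $\operatorname{GMap}(X,Y)$ is homologically contractible if and only if $Y$ is rationally connected.*

**Corollary D.**

1. *Gaitsgory's Conjecture 1.8.6 holds.*
2. *Let $G$ be connected reductive and let $H\subset G$ be any closed subgroup. Let $\mathrm{Bun}_G^{H(\mathrm{gen})}$ classify $G$-bundles with a generic reduction to $H$. Then the pullback $\mathrm{Dmod}(\mathrm{Bun}_G)\to\mathrm{Dmod}(\mathrm{Bun}_G^{H(\mathrm{gen})})$ is fully faithful.*

Part 2 removes the hypothesis that $G/H$ is rational from Barlev's theorem.

### Method

A compact family of rational points of $Y$ becomes null-homotopic on a family of finite covers of $X$. This is a form of the decomposition of the diagonal [BS]. As in [GHS, dJS], we move these covers towards a split cover.

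We show that, after attaching rational curves, the whole null-homotopy moves a little with the covers. The attached curves are the teeth of [KMM]. They are switched on and off by cutoff functions, an idea found in [Ta] and [HW].

The main point is to arrange that the small motion takes place in one algebraic family over $\mathbb A^1$, whose fibres converge *uniformly* to the split cover at infinity. Generic topological triviality then carries the null-homotopy to the split cover, where it gives a null-homotopy in $Y(K)$.

### Standard facts used

Besides resolution of singularities and basic deformation theory, we use the following.

**(S1)** On a smooth projective rationally connected variety over an algebraically closed field of characteristic $0$, every finite set of points lies on a very free rational curve. Rational connectedness is deformation invariant in smooth projective families [Ko, IV.3.9, IV.3.11].

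**(S2)** A smooth projective rationally connected $K$-variety has a $K$-point. A variety fibred over a rationally connected base, with rationally connected general fibre, is rationally connected. The base of the maximal rationally connected fibration is not uniruled [GHS].

**(S3)** Let $F\to B$ be a morphism of quasi-projective complex schemes, and let $F'\subset F$ be closed. Then $B$ has a finite partition into connected locally closed subvarieties, over each of which the pair $(F,F')$ is topologically locally trivial [Ve, §§4–5], [GM, I.1.5–1.7].

**(S4)** Semialgebraic pairs can be triangulated. In particular, a compact semialgebraic subset of a semialgebraic set has arbitrarily small neighbourhoods that deformation retract onto it.

## 2. A polynomial model

### Reduction to $K=\mathbb C(t)$

Choose a finite map $t:X\to\mathbb P^1$. For $S=\operatorname{Spec}R$, let $R(t)$ be the localization of $R[t]$ at the polynomials whose coefficients generate the unit ideal.

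Suppose $U\subset S\times X$ is open and meets every fibre. The image of its complement in $S\times\mathbb A^1$ is closed and contains no fibre. If this image is defined by polynomials $g_i$ of degree at most $d$, then $\sum t^{i(d+1)}g_i$ vanishes on it and is invertible in $R(t)$. Hence
$$\operatorname{Sect}(Y)(S)=Y\big(K\otimes_{k(t)}R(t)\big).$$
So $\operatorname{Sect}(Y)$ is unchanged if we replace $X$ by $\mathbb P^1$ and $Y$ by its Weil restriction to $k(t)$. The Weil restriction is geometrically a product of conjugates of $Y$, so the hypotheses of Theorems A and B are preserved. We may therefore assume $K=k(t)$.

Let $Y\subset\mathbb P^N_K$ be locally closed. Let $C_d(Y)$ be the quasi-affine $k$-scheme of nonzero vectors $v\in(k[t]_{\le d})^{N+1}$ with $[v]\in Y$. Put $C(Y)=\operatorname{colim}_dC_d(Y)$. Models of this kind go back to Drinfeld; compare [Ba, §3] and [BKS].

**Lemma 2.1.** *The map $C(Y)\to\operatorname{Sect}(Y)$ is an isomorphism on homology. For $k=\mathbb C$ it is an equivalence of homotopy types.*

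*Proof.* Zariski locally on $S$, some homogeneous coordinate of a given $S$-point is invertible in $R(t)$, and we can clear denominators. So the map is Zariski locally surjective. It therefore suffices to show that its Čech nerve is constant up to equivalence.

The $j$-th term of the nerve is the ind-scheme of tuples $(v_0,\dots,v_j)$ of $K$-proportional vectors in $C(Y)$. On its part of degree at most $d$, consider the $\mathbb A^1$-homotopy
$$v_i\longmapsto(1-s)v_i+s\,t^{d+1}v_0\qquad(i\ge1).$$
These vectors are never zero. The homotopy connects both $(v_0,\dots,v_j)$ and $(v_0,\dots,v_0)$ to $(v_0,t^{d+1}v_0,\dots,t^{d+1}v_0)$. Hence the projection to $v_0$ and the diagonal are inverse equivalences in the colimit. ∎

Thus $H_\bullet(\operatorname{Sect}Y)=\operatorname{colim}_dH_\bullet(C_d(Y))$. This commutes with extension of algebraically closed ground fields, and over $\mathbb C$ it is singular homology. By the Lefschetz principle it suffices to prove our theorems for $k=\mathbb C$. Through §5 we take $K=\mathbb C(t)$, and $C(Y)$ has the direct limit of the analytic topologies.

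### Families

Parameter spaces $T$ are compact and metrizable. A *lift* of a map $f:T\to Y(K)$ is a continuous map $v:T\to C_d(Y)$, for some $d$, with $[v_p]=f_p$ for all $p\in T$. We call $f$ a *family* if it has lifts locally on $T$.

**(F1)** Morphisms carry families to families, because they are locally given by homogeneous polynomials. So the notion does not depend on the embedding. A pair of families is a family in the product. The set of $p$ for which $f_p$ lies in a given open subscheme is open in $T$.

**(F2)** Every family has a global lift. Indeed, local lifts $v_i$ of degree at most $d$ and a partition of unity $\rho_i$ give the lift $\sum\rho_it^{i(d+1)}v_i$. Any two lifts $v,v'$ of degree at most $d$ are homotopic through lifts: join each to $t^{d+1}v$ by a segment. Consequently, homotopy classes of families are the same as homotopy classes of maps $T\to C(Y)$.

**(F3)** Given any collection of nonzero polynomials of bounded degree in $\mathbb C[t,s_1,\dots,s_r]$, there is a point $s\in K^r$ at which none of them vanishes. If $d$ bounds the degrees, take $s_i=t^{(d+1)^i}$.

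**Lemma 2.2.** *Let $W$ be quasi-projective, and let $\psi:W\to\mathbb A^n_K$ be smooth of relative dimension $m-1$. Every family $w$ in $W(K)$ lies in an affine open subset that carries functions $x_2,\dots,x_m$ for which $(\psi,x_2,\dots,x_m)$ is étale.*

*Proof.* Let $G_i$ be forms of equal positive degree that cut out the boundary of $W$ in its projective closure. Apply (F3) to the polynomials $\sum s_iG_i(v_p)$, where $v$ lifts $w$. This gives an affine open subset containing the family. So we may assume $W$ is affine.

Take for $x_2,\dots,x_m$ linear combinations of the coordinate functions, with indeterminate coefficients $s$. Then $dx_2\wedge\dots\wedge dx_m$ is a section of $\det\Omega_{W/\mathbb A^n}$. At each point of $W$ it is a nonzero polynomial in $s$. Embed this line bundle as a direct summand of a free module, evaluate at $w_p$, and clear denominators. By (F3), some $s$ makes the section nonzero at every $w_p$. Now shrink $W$ as in the first paragraph. ∎

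## 3. Attaching teeth in families

Let $Y$ be a smooth projective rationally connected $K$-variety of positive dimension. For $n\ge1$, consider
$$\varphi:\overline W=\operatorname{Sym}^n(Y\times\mathbb P^1)\longrightarrow\operatorname{Sym}^n\mathbb P^1=\mathbb P^n.$$
We regard $\mathbb P^n$ as the space of nonzero polynomials of degree at most $n$ in a variable $z$, up to scalars.

Fix $Q=\prod_{i=1}^n(z-q_i)$ with distinct $q_i\in K$. Let $A\subset\mathbb P^n$ be the affine space of polynomials $R$ with $R(q_1)=1$. It is stable under translation by multiples of $Q$. Let $A^\circ\subset A$ consist of those $R$ with $n$ distinct roots in $\mathbb A^1$, none of which is a root of $Q$. Then $W^\circ=\varphi^{-1}(A^\circ)$ is smooth over $A^\circ$. Write $\mathbb D_r=\{\mu\in\mathbb C:|\mu|\le r\}$.

**Proposition 3.1.** *Let $w:T\to W^\circ(K)$ be a family. There exist*

- *a finite-dimensional $\mathbb C$-subspace $V\subset K$ containing $1$, and a linear form $\ell$ on $V$ with $\ell(1)=1$;*
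- *a number $r>0$, a continuous map $u:T\times\mathbb D_r\to V$, and a family $(w_{p,\mu})$ in $W^\circ(K)$ parametrized by $T\times\mathbb D_r$,*

*such that*
$$w_{p,0}=w_p,\qquad\varphi(w_{p,\mu})=\varphi(w_p)+u(p,\mu)Q,\qquad\ell(u(p,\mu))=\mu.$$
*If $n=1$ and $Y^0\subset Y$ is dense and open, we can also arrange that $w_{p,\mu}\in(Y^0\times\mathbb P^1)(K)$ for all $\mu\ne0$.*

*Proof.* **Step 1: coordinates.** Choose affine coordinates $(\beta,x_1)$ on $A$ such that translation by $Q$ fixes $\beta$ and adds $1$ to $x_1$. By Lemma 2.2, the family lies in an affine open $W\subset W^\circ$ with étale coordinates $(\beta,x)$, where $x=(x_1,\dots,x_m)$.

Spread everything out over an open subset of the $t$-line. We obtain a smooth projective family $\mathcal Y$ with rationally connected fibres $\mathcal Y_t$. We also obtain a smooth closed subvariety $\mathcal W\subset\mathbb C^\nu$ with generic fibre $W$ and étale coordinates $(t,\beta,x)$. A point of $\mathcal W$ consists of a value of $t$, a polynomial $R$ with distinct roots $z_1,\dots,z_n$ at which $Q\neq0$, and points $y_1,\dots,y_n\in\mathcal Y_t$.

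For the last assertion, we also choose a nonzero function $G$ on $W$ vanishing outside $Y^0\times\mathbb P^1$. We spread it out so that it vanishes identically on no fibre $\mathcal W_t$.

**Step 2: teeth.** A *tooth* on an analytic open set $O\subset\mathcal W$ is a map $\Theta(w,s)$ with a denominator $B(w,s)$, satisfying the following conditions.

- $B$ and $B\Theta$ are polynomials in $s$ with coefficients holomorphic in $w\in O$.
- $B(w,0)\ne0$ and $\Theta(w,0)=w$.
- Wherever $B\ne0$, the point $\Theta(w,s)$ lies in $\mathcal W$, has the same $(t,\beta)$ as $w$, and satisfies $x_1(\Theta(w,s))=x_1(w)+s$.

Its *direction* at $w$ is $v(w)=\partial_s\,x(\Theta(w,s))|_{s=0}\in\{1\}\times\mathbb C^{m-1}$.

*Claim: at every point of $\mathcal W$, the directions of teeth contain a nonempty open subset of $\{1\}\times\mathbb C^{m-1}$.*

Given $\gamma:\mathbb P^1\to\mathcal Y_t$ with $\gamma(z_i)=y_i$, consider the curve
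$$s\longmapsto\sum_{(R+sQ)(z)=0}(\gamma(z),z)\in\operatorname{Sym}^n(\mathcal Y_t\times\mathbb P^1),\tag{1}$$
where roots are counted in $\mathbb P^1$ with multiplicity. Its derivative at $s=0$ is $(\dot z_i\gamma'(z_i),\dot z_i)_i$, with $\dot z_i=-Q(z_i)/R'(z_i)\ne0$. So tuples $(\gamma'(z_i))_i$ correspond to directions by an affine isomorphism.

By (S1) there is a very free curve through the $y_i$. Precompose it with a self-map of $\mathbb P^1$ of degree at least $2n$ that sends each $z_i$ to a preimage of $y_i$. The resulting $\gamma$ satisfies
$$H^1\big(\mathbb P^1,\gamma^*T_{\mathcal Y_t}(-2\textstyle\sum z_i)\big)=0.$$
This has two consequences [Ko, II.1.7, II.3.5]. First, as $\gamma$ moves with the values $\gamma(z_i)$ fixed, the tuples $(\gamma'(z_i))_i$ fill an open set. Second, the scheme of pairs $(w,\gamma)$ is smooth over $\mathcal W$ at these curves, so each of them extends to a local holomorphic section $w\mapsto\gamma_w$.

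Formula (1) is algebraic in $(w,\gamma,s)$. Choose a principal Zariski neighbourhood $\{B\ne0\}$ of $(w,\gamma,0)$ that it maps into $\mathcal W$. Substituting $\gamma_w$ and replacing $B$ by a power gives a tooth. This proves the claim.

For the last assertion, also prescribe $\gamma(z')=y'$, where $(y',z')\in\mathcal W_t$ has $G\ne0$ and $z'\ne z_1$. The curve (1) then meets $\{G\neq0\}$, and this is an open condition. So we may assume that each tooth has a parameter $s^*\neq0$ with
$$B(w,s^*)\ne0\quad\text{and}\quad G(\Theta(w,s^*))\ne0\qquad\text{for all }w\in O.\tag{2}$$

**Step 3: a local addition.** The vector fields $\partial/\partial x_i$ on $\mathcal W$ extend to polynomial vector fields on $\mathbb C^\nu$. Let $N\ge1$ bound their degrees. For $\xi\in\mathbb C^m$, let $w\oplus\xi$ be the image of $w$ under the time-one flow of $\sum\xi_i\,\partial/\partial x_i$. There is $c>0$ such that
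$$|\xi|<c(1+|w|)^{-N}\ \Longrightarrow\ w\oplus\xi\in\mathcal W\text{ is defined and }|w\oplus\xi-w|\le1.\tag{3}$$
This operation is holomorphic, preserves $(t,\beta)$, and adds $\xi$ to $x$.

By (F2), there are nonzero polynomials $b_p$ such that $b_p$ and $b_pw_p$ are polynomial of degree at most some $d\ge1$ and depend continuously on $p$. Put $h_p=b_p^N$ and $e=Nd$. We have $1+|w_p(t)|\le\mathrm{const}\cdot(1+|t|)^d/|b_p(t)|$. Hence there is $c'>0$ such that
$$w=w_p(t),\ \xi=h_p(t)\eta\ \text{ satisfy the bound in (3) whenever }b_p(t)\ne0,\ |\eta|\le c'(1+|t|)^{-e}.\tag{4}$$
We will only use perturbations of this form near the zeros of $b_p$. This is why bad fibres and colliding poles need no further analysis.

**Step 4: choosing the teeth.** Fix $p\in T$ and $em+1$ distinct points $a_j\in\mathbb C$ with $b_p(a_j)\ne0$. Call one index *distinguished*. Choose teeth $\Theta_j$ on neighbourhoods $O_j$ of $w_p(a_j)$, with directions $v_j$ at these points, so that
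$$(v_j,a_jv_j,\dots,a_j^{e-1}v_j),\quad j\text{ not distinguished},\quad\text{form a basis of }(\mathbb C^m)^e.\tag{5}$$
This is possible by Step 2, because the determinant is a nonzero polynomial in the directions. To see that it is nonzero, take a basis of $\mathbb C^m$ inside $\{1\}\times\mathbb C^{m-1}$, use each member $e$ times, and apply Vandermonde's formula.

Call such a collection of teeth a *block*. The conditions on a block are open in $p$ and the $a_j$. So finitely many blocks serve for all of $T$, and we may move the points $a_j$ slightly to make them all distinct. We obtain:

- a finite index set $J$, partitioned into blocks, with set of distinguished indices $J_0$;
- open discs $\Delta_j$ centred at $a_j$, with disjoint closures;
- compact sets $T_j\subset T$ and continuous functions $\rho_j\ge0$ supported in the interior of $T_j$, both depending only on the block of $j$.

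We choose these so that every $p$ has $\rho_j(p)>0$ for some block. We also require, for $p\in T_j$, that $b_p$ has no zero on $\overline\Delta_j$, that $w_p(\overline\Delta_j)\subset O_j$, and that (5) holds for the block of $j$.

**Step 5: the matching equations.** Let $\Delta_j'\subset\Delta_j$ be the closed concentric disc of half the radius, and put $\Omega_j=\Delta_j\setminus\Delta'_j$. Write $H^\infty$ for bounded holomorphic functions. Every $E\in H^\infty(\Omega_j)$ has a Laurent decomposition $E=E^++E^-$. Here $E^+\in H^\infty(\Delta_j)$, and $E^-\in H^\infty(\mathbb P^1\setminus\Delta_j')$ vanishes at $\infty$. Both projections are bounded operators.

Let $p\in T_j$, and let $\zeta\in H^\infty(\Delta_j)^m$ and $\varepsilon\in\mathbb C$ be small. Since the coordinates are étale, on $\Omega_j$ we can write
$$\Theta_j\Big(w_p\oplus h_p\zeta,\ \frac{\varepsilon}{t-a_j}\Big)=w_p\oplus h_p\big(\zeta+\varepsilon E_j(p,\zeta,\varepsilon)\big).\tag{6}$$
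The map $E_j$ takes values in $H^\infty(\Omega_j)^m$. On a ball independent of $p$, it is bounded, holomorphic in $(\zeta,\varepsilon)$, and jointly continuous. Moreover
$$E_j^-(p,0,0)=\frac{v_j}{h_p(a_j)\,(t-a_j)},\tag{7}$$
where $v_j$ is the direction of $\Theta_j$ at $w_p(a_j)$.

Take unknowns $\zeta_j\in H^\infty(\Delta_j)^m$ and $s_j\in\mathbb C$ for $j\in J$. Put
$$\varepsilon_j=\rho_j(p)s_j,\qquad E_j=E_j(p,\zeta_j,\varepsilon_j),\qquad\eta=\sum_j\varepsilon_jE_j^-,$$
with $\varepsilon_jE_j=0$ for $p\notin T_j$. Let $M(\eta)\in(\mathbb C^m)^e$ be the coefficients of $t^{-1},\dots,t^{-e}$ in the expansion of $\eta$ at infinity. We solve
$$\zeta_j+\varepsilon_jE_j^+-\sum_{i\ne j}\varepsilon_iE_i^-\big|_{\Delta_j}=0\quad(j\in J),\qquad M(\eta)=0,\qquad\sum_{j\in J_0}\varepsilon_j=\mu.\tag{8}$$

At $s=0$, the left sides equal $(\zeta,0,0)$. By (5) and (7), the derivative $L_p:\mathbb C^J\to\mathbb C^{em+1}$ of the last two left sides with respect to $s$ at the origin is surjective. It depends continuously on $p$.

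Substitute $s=L_p^*(L_pL_p^*)^{-1}s'$. In the unknowns $(\zeta,s')$, the derivative of the system at the origin is block triangular with identity diagonal blocks. Apply the inverse function theorem with parameter $p$ in the compact space $T$. For small $r$, it gives a solution that is continuous on $T\times\mathbb D_r$ and zero at $\mu=0$.

**Step 6: the new sections.** Call $j$ *active* at $p$ if $p\in\operatorname{supp}\rho_j$. Define
$$\sigma=\begin{cases}\Theta_j\big(w_p\oplus h_p\zeta_j,\ \varepsilon_j/(t-a_j)\big)&\text{on }\Delta_j,\ j\text{ active},\\ w_p\oplus h_p\eta&\text{outside the active discs }\Delta'_j.\end{cases}$$
Outside the active discs $\Delta_j'$, the function $\eta$ is holomorphic, uniformly small, and $O(t^{-e-1})$ at infinity. By the maximum principle, the bound in (4) holds there for small $r$. So the second formula makes sense off the zeros of $b_p$. By (3), $\sigma-w_p$ is bounded there, so it extends holomorphically across these zeros and across $\infty$.

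On $\Omega_j$, the first equation of (8) says that $\zeta_j+\varepsilon_jE_j=\eta$. By (6), the two formulas agree. Thus $\sigma$ is meromorphic on $\mathbb P^1$. It defines a point $w_{p,\mu}\in W(K)$, and $w_{p,0}=w_p$.

We check that these points form a family near a given $p_0$. When $\varepsilon_j=0$ and $p\in T_j$, the two formulas agree on all of $\Delta_j$. So near $p_0$ we may use the discs that are active at $p_0$. Let $D$ bound the degrees in $s$ of $B_j$ and $B_j\Theta_j$. On $\Delta_j$, a holomorphic denominator for $\sigma$ is
$$(t-a_j)^D\,B_j\big(w_p\oplus h_p\zeta_j,\ \varepsilon_j/(t-a_j)\big).$$
It is continuous in $(p,\mu)$ and has no zero on $\Omega_j$. Its zeros are therefore those of a monic polynomial $c_j$ of locally constant degree, continuous in $(p,\mu)$. Hence $b_p\prod_jc_j\cdot\sigma$ is a polynomial vector of bounded degree. Its values at large $t$ with $b_p(t)\neq0$ are continuous in $(p,\mu)$, and so are its coefficients. This gives a local lift.

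By construction, $\beta(\sigma)=\beta(w_p)$. The function $u=x_1(\sigma)-x_1(w_p)$ is holomorphic outside the active discs and vanishes at $\infty$. On an active disc it is $\varepsilon_j/(t-a_j)$ plus a holomorphic function. Therefore
$$u=\sum_j\frac{\varepsilon_j}{t-a_j}.$$
Let $V$ be spanned by $1$ and the functions $1/(t-a_j)$. Define $\ell$ to be $1$ on the function $1$ and on $1/(t-a_j)$ for $j\in J_0$, and to be $0$ on the other basis vectors. Then $\ell(u)=\mu$ by (8).

Finally, if $\mu\ne0$, then some $\varepsilon_j\ne0$. Under (2), $G(\sigma(t))\ne0$ at the point $t=a_j+\varepsilon_j/s_j^*$, which lies in $\Delta_j$ for small $r$. This proves the last assertion. ∎

**Corollary 3.2.** *Let $Y$ be a smooth rationally connected $K$-variety and let $Y^0\subset Y$ be dense and open. Every family $f$ in $Y(K)$ extends to a family $(f_{p,\mu})$, $\mu\in[0,r]$, with $f_{p,0}=f_p$ and $f_{p,\mu}\in Y^0(K)$ for $\mu>0$.*

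*Proof.* We may assume $\dim Y>0$. Apply the proposition to a smooth projective compactification of $Y$, with $n=1$, $Q=z$ and $w_p=(f_p,-1)$. Then project to the first factor. ∎

## 4. Proof of Theorem A

Assume first that $Y$ is projective of positive dimension. By (S2), choose $g\in Y(K)$. We show that every family $f:T\to Y(K)$ is homotopic to the constant family $g$. By (F2), this implies that $C(Y)$ is weakly contractible.

**Step 1: a homotopy on a cover.** By (S1), the geometric generic point of $Y$ is joined to $g$ by a rational curve. This curve is defined over a finite extension of $K(Y)$, say of degree $n$. Choosing a primitive element and spreading out, we obtain:

- a dense open $Y^0\subset Y$, and a closed subscheme $Y'\subset Y^0\times\mathbb A^1$ that is finite étale of degree $n$ over $Y^0$;
- a morphism $\gamma:Y'\times\mathbb A^1\to Y$ with $\gamma(y,z,0)=y$ and $\gamma(y,z,1)=g$.

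Let $P_y$ be the monic polynomial in $z$ that defines $Y'$ over $y$. Put $\overline W=\operatorname{Sym}^n(Y\times\mathbb P^1)$, and define
$$H:Y^0\times\mathbb A^1\to\overline W,\qquad H(y,\theta)=\sum_{P_y(z)=0}(\gamma(y,z,\theta),z),$$
$$\delta:Y\times\mathbb P^n\to\overline W,\qquad\delta(y,R)=\sum_{R(z)=0}(y,z).$$
Then $\varphi(H(y,\theta))=[P_y]$, $H(y,0)=\delta(y,P_y)$ and $H(y,1)=\delta(g,P_y)$.

By Corollary 3.2, we may assume that $f$ lies in $Y^0(K)$. Lift the family $[P_{f_p}]$ to a continuous map $p\mapsto\Pi_p\in\mathcal E\setminus0$. Here $\mathcal E\subset\mathbb C[t,z]$ is the space of polynomials of bidegree at most $(d,n)$, for some $d$.

Put $q_i=i\,t^{d+1}$ for $1\le i\le n$, and $Q=\prod(z-q_i)$. Then
$$\Pi(q_i)\ne0\quad\text{for every }\Pi\in\mathcal E\setminus0\text{ and every }i.\tag{9}$$
In particular, $R_p=\Pi_p/\Pi_p(q_1)$ lies in $A^\circ(K)$. The fibre $\varphi^{-1}(Q)$ is $Y^n$, and $\delta(y,Q)=(y,\dots,y)$.

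**Step 2: moving the homotopy a little.** Choose continuous functions $\chi,\theta:[0,1]\to[0,1]$ as follows. We take $\chi(0)=\chi(1)=1$ and $\chi=0$ on $[\frac14,\frac34]$. We take $\theta=0$ on $[0,\frac13]$ and $\theta=1$ on $[\frac23,1]$. For $(p,\tau,\lambda)\in T\times[0,1]\times\mathbb D_r$, put
$$w_{p,\tau,\lambda}=\begin{cases}\delta(f_p,\ R_p+\chi(\tau)\lambda Q)&\tau\le\frac13,\\ H(f_p,\theta(\tau))&\frac14\le\tau\le\frac34,\\ \delta(g,\ R_p+\chi(\tau)\lambda Q)&\tau\ge\frac23.\end{cases}$$
The formulas agree on overlaps. For small $r$, they define a family in $W^\circ(K)$.

Apply Proposition 3.1 to this family, shrink $r$, and substitute $\mu=(1-\chi(\tau))\lambda$. We obtain $V$, $\ell$, a family $\widetilde w_{p,\tau,\lambda}$, and a continuous $V$-valued function $\widetilde u=\chi(\tau)\lambda+u$. They satisfy
$$\varphi(\widetilde w_{p,\tau,\lambda})=R_p+\widetilde uQ,\qquad\ell(\widetilde u)=\lambda.\tag{10}$$
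At $\tau=0$ and $\tau=1$ we have $\mu=0$ and $\widetilde u=\lambda$. There $\widetilde w$ equals $\delta(f_p,R_p+\lambda Q)$ and $\delta(g,R_p+\lambda Q)$ respectively.

**Step 3: continuation in $\lambda$.** Since $R_p$ and $Q$ are linearly independent, the two end families extend to all $\lambda\in\mathbb P^1(\mathbb C)$. Their values at $\infty$ are $(f_p,\dots,f_p)$ and $(g,\dots,g)$ in $\varphi^{-1}(Q)$. Choose lifts
$$v^0,v^1:T\times\mathbb P^1(\mathbb C)\to C_D(\overline W).$$
By (F2), we may take $D$ so large that $C_D(\overline W)$ also contains a lift of the entire family $\widetilde w$, together with homotopies through lifts from its two ends to $v^0$ and $v^1$.

Consider the quasi-projective complex scheme
$$F=\big\{(v,\Pi,u)\in C_D(\overline W)\times(\mathcal E\setminus0)\times V\ :\ \varphi([v])=[\Pi+u\,\Pi(q_1)\,Q]\big\}.$$
The polynomial in brackets is never zero, by (9). The defining condition is Zariski closed, because the graph of $\varphi$ is closed. Map $F$ to $\mathbb C$ by $\ell(u)$, and denote the fibres by $F_\lambda$. There are maps
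$$\alpha^i_\lambda:T\to F_\lambda,\qquad p\mapsto(v^i(p,\lambda),\Pi_p,\lambda)\qquad(i=0,1),$$
which depend continuously on $\lambda\in\mathbb C$.

By (10), $\alpha_\lambda^0$ and $\alpha^1_\lambda$ are homotopic in $F_\lambda$ for every $\lambda\in\mathbb D_r$. By (S3), $F\to\mathbb C$ is topologically locally trivial outside a finite set $\Sigma$. The condition that $\alpha^0_\lambda$ and $\alpha^1_\lambda$ are homotopic is therefore open and closed on the connected set $\mathbb C\setminus\Sigma$. So it holds for all $\lambda\notin\Sigma$, and in particular for all large $\lambda$.

**Step 4: passing to infinity.** Write $C^1_D$ for the set of unit vectors in $C_D$, and replace $v$ by $v/|v|$ throughout. By (S4), the compact set $C_D^1(\varphi^{-1}Q)$ is a retract of a neighbourhood $\mathcal N$ in the compact set $C^1_D(\overline W)$.

*Claim: for $|\lambda|$ large, every point of $F_\lambda$ has $v\in\mathcal N$.*

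Take a sequence $(v_i,\Pi_i,u_i)$ in $F$ with $\ell(u_i)\to\infty$. Then $|u_i|\to\infty$. We may rescale so that $|\Pi_i|=1$. After passing to a subsequence, we may assume
$$v_i\to v,\qquad\Pi_i\to\Pi\ne0,\qquad u_i/|u_i|\to u\ne0.$$
Then
$$|u_i|^{-1}\big(\Pi_i+u_i\Pi_i(q_1)Q\big)\longrightarrow u\,\Pi(q_1)\,Q$$
in a fixed finite-dimensional space. The limit is nonzero by (9). Since the graph of $\varphi$ is closed, $\varphi([v])=[Q]$. This proves the claim.

Fix a large $\lambda$. By Step 3, $v^0(\cdot,\lambda)$ and $v^1(\cdot,\lambda)$ are homotopic in $\mathcal N$. Moving $\lambda$ radially to $\infty$ gives a homotopy in $\mathcal N$ from $v^i(\cdot,\lambda)$ to $v^i(\cdot,\infty)$. Applying the retraction, we find that $v^0(\cdot,\infty)$ and $v^1(\cdot,\infty)$ are homotopic in $C_D(\varphi^{-1}Q)$.

Thus $(f,\dots,f)$ and $(g,\dots,g)$ are homotopic families in $Y^n(K)$. Projecting to the first factor proves the projective case.

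**Step 5: open varieties.** Let $Y$ be dense and open in a smooth projective $\overline Y$. Corollary 3.2, applied to a point of $\overline Y(K)$, shows that $Y(K)\ne\emptyset$.

Let $f$ be a family in $Y(K)$ parametrized by a sphere. By the projective case, it extends to a family in $\overline Y(K)$ parametrized by the ball. Apply Corollary 3.2 to this extension. At $\mu=r$ the whole ball lies in $Y(K)$, and the boundary sphere lies in $Y(K)$ for all $\mu\in[0,r]$. So $f$ is null-homotopic in $Y(K)$. ∎

## 5. Proof of Theorem B

We need a version of the Vietoris–Smale argument [Sm] that controls degrees.

Let $\pi:Y\to Z$ be projective. Let $Z^0\subset Z$ be an open subset such that $C(Y_z)$ is weakly contractible for every $z\in Z^0(K)$. Fix $e$, put $B=C_e(Z^0)$, and set
$$E_d=\{(v,b)\in C^1_d(Y)\times B:\ \pi([v])=[b]\}.$$
The projection $E_d\to B$ is proper, because $\pi$ is projective. Its fibre over $b$ is $C^1_d(Y_{[b]})$.

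**Lemma 5.1.** *For all $d$ and $j$ there is $D\ge d$ with the following property. Let $(L,L')$ be a finite simplicial pair of dimension at most $j$, let $b:L\to B$ be continuous, and let $f:L'\to E_d$ lie over $b|_{L'}$. Then, for every $\epsilon>0$, the map $f$ extends to a map $L\to E_D$ whose projection to $B$ is $\epsilon$-close to $b$.*

*Proof.* For $d'\ge d$, consider the set of points of $B$ over which the fibre of $E_{d'}$ is nonempty and the inclusion of the fibre of $E_d$ into it is null-homotopic. These sets increase with $d'$. They cover $B$, since the fibres of $E_d$ are compact polyhedra. They are constructible, by (S3) applied to the corresponding spaces without the normalization $|v|=1$. Since $\mathbb C$ is uncountable, one of them is all of $B$.

Iterate this choice to obtain $d=d_0\le d_1\le\dots\le d_{j+1}=D$.

By properness and (S4), every neighbourhood $O$ of a point of $B$ contains a smaller neighbourhood $O'$ for which $E_{d_i}|_{O'}\to E_{d_{i+1}}|_O$ is null-homotopic. Since $b(L)$ is compact, we can therefore choose $\epsilon=\epsilon_j>\dots>\epsilon_0>0$ with the following property. For $y\in b(L)$ and $1\le i\le j$, the part of $E_{d_i}$ over the $2\epsilon_{i-1}$-ball about $y$ is null-homotopic in the part of $E_{d_{i+1}}$ over the $\epsilon_i/2$-ball about $y$.

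Subdivide $L$ so that the image of each simplex has diameter less than $\epsilon_0/2$. Lift the vertices outside $L'$ to $E_{d_1}$. By induction on $i$, the chosen property extends $f$ over the $i$-skeleton, with values in $E_{d_{i+1}}$ and with projection $\epsilon_i$-close to $b$. ∎

**Proof of part 1 when $Z\subset\mathbb A^n$ is open and $z=0$.** In this case $Y$ is rationally connected by (S2). Choose a nonzero polynomial $G$ such that $Z^0=\{G\ne0\}$ lies in $Z$ and $\pi$ is smooth over $Z^0$. By (S1) and Theorem A, Lemma 5.1 applies to $Z^0$.

Let $L$ be a closed ball of dimension $j\ge0$, and let $f$ be a family in $Y_0(K)$ parametrized by $\partial L$. We show that $f$ extends over $L$. The case $j=0$ gives nonemptiness.

By Corollary 3.2, deform $f$ to a family $f_{p,\mu}$, $\mu\in[0,r]$, such that $z_{p,\mu}=\pi(f_{p,\mu})$ lies in $Z^0(K)$ for $\mu>0$. By (F3), choose $q\in K^n$ such that $G(\mu q)\neq0$ and
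$$G\big((1-\tau)z_{p,\mu}+\tau\mu q\big)\ne0\qquad\text{for all }p,\ \tau\in[0,1],\ \mu\in(0,r].$$
Here (F3) is applied for $\tau>0$; for $\tau=0$ the inequality already holds.

Now let $\tau$ be a continuous function $L\to[0,1]$ that is $0$ on $\partial L$ and $1$ near the centre, and let $p$ be the radial projection. Then $(1-\tau)z_{p,\mu}+\tau\mu q$ is a family on $L\times[0,r]$. It equals $0$ at $\mu=0$ and lies in $Z^0(K)$ for $\mu>0$. Lift it to $b:L\times[0,r]\to C_e(Z)$. Also lift $f_{p,\mu}$ to $v:\partial L\times[0,r]\to C_d^1(Y)$.

Apply Lemma 5.1 for each $\mu>0$, with $\epsilon=\mu$. We get maps $v^\mu:L\to C^1_D(Y)$ extending $v(\cdot,\mu)$, where **$D$ does not depend on $\mu$**. By properness, as $\mu\to0$, every sequence of points of $v^\mu(L)$ has a subsequence converging to a point of $C^1_D(Y_0)$.

Hence, for small $\mu$, both $v^\mu(L)$ and $v(\partial L\times[0,\mu])$ lie in a neighbourhood that retracts onto $C^1_D(Y_0)$. Together they form a ball with boundary $v(\cdot,0)$. Applying the retraction gives the required extension.

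**Proof of part 1 in general.** Let $n=\dim Z$. By Theorem A we may assume $n\ge1$. Let $\overline Z$ be a projective closure of $Z$. Take $n$ general hyperplanes through $z$, and one further general hyperplane. They define a finite map $\psi:\overline Z\to\mathbb P^n$ with $\psi(z)=0\in\mathbb A^n$. By Bertini's theorem, $\psi$ is étale along $\psi^{-1}(0)$, and all points of this fibre other than $z$ lie in the open subset of $Z$ over which $\pi$ is smooth.

Let $U\subset\mathbb A^n$ be a neighbourhood of $0$ over which $\psi$ is finite étale, with $\psi^{-1}U\subset Z$. Let $Y^\dagger\to U$ be the Weil restriction of $Y|_{\psi^{-1}U}$ along $\psi$. It is projective and surjective, with geometrically connected fibres and rationally connected generic fibre.

Étale locally near $0$, the scheme $Y^\dagger$ is the fibre product of the restrictions of $Y$ to the sheets of $\psi$. All factors but one are smooth over $U$, and the remaining factor is smooth over $K$. After shrinking $U$, it follows that $Y^\dagger$ is a smooth variety.

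By the previous case, $C(Y_0^\dagger)$ is weakly contractible. But $Y_0^\dagger=Y_z\times Y''$ for a projective $K$-scheme $Y''$, which consequently has a $K$-point. So $Y_z$ is a retract of $Y_0^\dagger$, and $C(Y_z)$ is weakly contractible.

**Proof of part 2.** Consider the space of pairs $(v,b)\in C(Y)\times C(Z)$ with $\pi([v])=[b]$. Its projection to $C(Y)$ is a weak equivalence by (F2). Its projection to $C(Z)$ therefore models the map $|\operatorname{Sect}Y|\to|\operatorname{Sect}Z|$.

By part 1, Lemma 5.1 applies with $Z^0=Z$. So, given a map $b$ from a ball to $C_e(Z)$, any lift over the boundary extends over the ball with projection arbitrarily close to $b$. Since $C_e(Z)$ is a Euclidean neighbourhood retract, sufficiently close maps are homotopic relative to the boundary. This is the lifting criterion for a weak equivalence. ∎

## 6. Proofs of Theorem C and Corollary D

**Proof of Theorem C.** One direction is Theorem A. For the other, we may assume $k=\mathbb C$. Suppose that $Y$ is not rationally connected.

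Resolve the maximal rationally connected fibration of $Y$. This gives morphisms $Y\leftarrow Y'\to Z$ of smooth projective varieties. The first is birational, and the second has rationally connected generic fibre. Here $m=\dim Z>0$, and $Z$ is not uniruled by (S2). By Theorem B, $\operatorname{GMap}(X,Y)$ and $\operatorname{GMap}(X,Z)$ have the same homotopy type. We show that $H_{2m}(\operatorname{GMap}(X,Z))\ne0$.

Let $\operatorname{colim}C_D$ be the polynomial model of $\operatorname{GMap}(X,Z)$ from §2. Lift the family of constant maps to $\iota:Z(\mathbb C)\to C_d$. It suffices to show that $\iota_*[Z]\ne0$ in $H_{2m}(C_D,\mathbb C)$ for every $D\ge d$.

Let $C'\subset C_D$ be the Zariski closed locus of constant maps, and let $c:C'\to Z$ record their value. Let $C''$ be the closure of $C_D\setminus C'$.

We claim that every point of $c(C'\cap C'')$ lies on a rational curve. A point of $C'\cap C''$ is a limit of nonconstant maps along a smooth pointed curve $(\Gamma,0)$. Resolve the rational map $\Gamma\times X\dashrightarrow Z$ by blowing up points. The fibre over $0$ is connected and has positive degree with respect to an ample bundle on $Z$. The strict transform of $X$ is contracted to the given point of $Z$, and all other components are rational. The claim follows.

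Since $Z$ is not uniruled, the constructible set $c(C'\cap C'')$ is not dense. Choose a closed coordinate ball in $Z(\mathbb C)$ disjoint from it. Let $\kappa:Z(\mathbb C)\to S^{2m}$ collapse the complement of the interior of this ball to the base point.

Define $C_D\to S^{2m}$ to be $\kappa\circ c$ on $C'$ and the base point on $C''$. This map is continuous. Its composite with $\iota$ is $\kappa$, which has degree one. Hence $\iota_*[Z]\ne0$. ∎

**Proof of Corollary D.** (1) Gaitsgory's targets are affine, and a smooth rational variety is rationally connected. So Theorem A applies to $\operatorname{GMap}(X,Y)$. Gaitsgory's Ran-space version of the space of rational maps has the same homology, by [Ba, §5.4 and §6.1].

(2) Barlev shows in [Ba, §6.2], using the Drinfeld–Simpson theorem, that $\mathrm{Bun}_G^{H(\mathrm{gen})}\to\mathrm{Bun}_G$ is an fppf locally trivial fibration with fibre $\operatorname{GMap}(X,G/H)$. That argument applies to every closed subgroup $H$. He also shows that pullback along such a fibration is fully faithful if the fibre is homologically contractible. The variety $G/H$ is smooth, quasi-projective and unirational, so Theorem A applies. ∎
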